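# The Ito–Lozovanu conjecture on syzygies of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an ample line bundle on a complex abelian variety $X$. Suppose that $(L^b\cdot B)>((p+2)b)^b$ for every abelian subvariety $B\subseteq X$ of dimension $b>0$. We prove that $L$ is basepoint free if $p=-1$, and satisfies property $(N_p)$ if $p\ge 0$. This settles the conjecture of Ito and Lozovanu in every dimension. We also prove Caucci's stronger form of the conjecture, and show that the inequalities $(L^b\cdot B)>(b+1)^b$ suffice for $|L|$ to separate any two points. The proofs compare the $M$-regularity threshold of the ideal sheaf of a point with the stability threshold of $L$.

## 1. Introduction

Throughout, $X$ is a complex abelian variety of dimension $g\ge1$ and $L$ is an ample line bundle on $X$. For an abelian subvariety $B\subseteq X$ of dimension $b>0$, put
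$$d(B)=(L^b\cdot B)^{1/b}.$$
The case $B=X$ is included.

In the theory of Pareschi and Popa [PP1, PP2], effective statements about $|L|$ follow from the $M$-regularity of twisted ideal sheaves of points. The basic invariant of this kind is the *basepoint-freeness threshold* of Jiang and Pareschi [JP]:
$$\beta(L)=\inf\{t\in\mathbb Q_{>0} : \mathcal I_0\langle tL\rangle \text{ is } M\text{-regular}\}.$$
Here $\mathcal I_0$ is the ideal sheaf of the origin, and rational twists are recalled in §2. The following facts are known.

* **(β1)** $\beta(L)\le 1$, with strict inequality if and only if $L$ is basepoint free [JP].
* **(β2)** If $p\ge0$ and $\beta(L)<1/(p+2)$, then $L$ satisfies $(N_p)$ ([JP] for $p=0$, and [C1, Theorem 1.1] in general).
* **(β3)** If $k\geq 0$ and $\beta(L)<1/(k+1)$, then $L$ is $k$-jet ample [C2, Theorem 1.1].

Recall that $(N_0)$ means projective normality, $(N_1)$ means that in addition the homogeneous ideal is generated by quadrics, and so on.

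### The problem

Ito [I1, Question 4.2] and Lozovanu [Lo, Conjecture 7.1] proposed that $L$ satisfies $(N_p)$ whenever $d(B)>(p+2)\dim B$ for all nonzero abelian subvarieties $B$. Caucci [C1] asked for the stronger inequality
$$\beta(L)\le\max_{B\neq0}\frac{\dim B}{d(B)}. \tag{1}$$
See [I2, §§1 and 3] for this formulation.

### Previous results

* Lazarsfeld, Pareschi and Popa [LPP] related $(N_p)$ to multiplier ideals and Seshadri constants.
* Inequality (1) was known for $g\le2$ by [I1, C1], following Küronya and Lozovanu [KL]. Ito [I2] proved it for $g=3$, improving on [Lo].
* In arbitrary dimension, the best bound was Jiang's [J1], which is (1) with the right side multiplied by $2$. The corresponding hypothesis on $(L^b\cdot B)$ is larger than conjectured by a factor $2^b$.
* Jiang [J1, J2] also treated very general $(X,L)$ of most polarization types, and improved the constants for fourfolds and simple fivefolds.
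* For *general* $(X,L)$, Ito [I4] obtained the sharp bound for projective normality.

The recently announced proof of Fujita's freeness conjecture [O] concerns the bundles $K_X+mL$ with $m\ge g+1$. On abelian varieties that statement already follows from Lefschetz's theorem, and it says nothing about primitive $L$.

### New results

**Theorem A.** *There is a nonzero abelian subvariety $B\subseteq X$ such that*
$$\beta(L)=\beta(L|_B)\le\frac{\dim B}{d(B)}.$$
*In particular, (1) holds for every polarized complex abelian variety.*

Together with (β1)–(β3), this gives the conjecture.

**Corollary 1.1.** *Let $p\ge-1$ be an integer. Suppose that $(L^b\cdot B)>((p+2)b)^b$ for every abelian subvariety $B$ of dimension $b>0$. Then $L$ is basepoint free and $(p+1)$-jet ample. If $p\ge0$, then $L$ satisfies $(N_p)$.*

To separate two points, Corollary 1.1 requires $(L^b\cdot B)>(2b)^b$, and Jiang's theorem requires $(L^b\cdot B)>(4b)^b$. Much less suffices.

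**Theorem B.** *Suppose that $(L^b\cdot B)>(b+1)^b$ for every abelian subvariety $B$ of dimension $b>0$. Then*
$$H^i(X,\mathcal I_{\{x,y\}}\otimes L\otimes P)=0$$
*for all $x\neq y$ in $X$, all $P\in\operatorname{Pic}^0(X)$ and all $i>0$. In particular, $|L|$ defines an injective morphism.*

For surfaces the hypothesis reads $L^2\ge10$ and $L\cdot E\ge3$ for all elliptic curves $E$. These are the numbers in Reider's criterion for abelian surfaces [BL, §10.4]. Theorem B makes no claim about tangent vectors.

### Method

We compare $\beta(L)$ with the stability threshold $\delta(L)$ of [FO, BJ]. This resembles [PP2, §3], where Pareschi and Popa compare the asymptotic $M$-regularity of ideals of points with an invariant of local positivity, the Seshadri constant, which by homogeneity is the same at every point. The known bound on $\beta(L)$ through the Seshadri constant misses (1) by a factor $g$ [I2, §3].

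**Theorem C.** *There is an abelian subvariety $B\subsetneq X$, possibly zero, with the following properties.*

1. *$\mathcal I_B\langle tL\rangle$ is IT(0) for every rational $t>\frac g{g+1}\delta(L)$.*
2. *For all $x,y\in X$, $\mathcal I_{(x+B)\cup(y+B)}\langle tL\rangle$ is IT(0) for every rational $t>\delta(L)$.*

Here IT(0) is the strong form of $M$-regularity. Since $\delta(L)\le(g+1)/d(X)$, Theorems A and B follow by induction on $g$.

Earlier approaches start with a divisor of high multiplicity at a point, and must then handle whatever log canonical centre appears. We start with a valuation computing $\delta(L)$ whose centre has minimal dimension. Homogeneity forces that centre to be a translate of an abelian subvariety.

Several tools come from K-stability. Zhuang [Z, §3] showed, for log Fano pairs, that intersections of $\delta$-minimizing centres are unions of such centres. We prove the version we need by the summation-formula argument of Xu and Zhuang [XZ]. Bases compatible with two filtrations, and their use to split off a fixed divisor, come from Abban and Zhuang [AZ]. The induction on abelian subvarieties follows [I2, J1].

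## 2. Preliminaries

### 2.1. Regularity of twisted sheaves

A coherent sheaf $\mathcal F$ on $X$ is *$M$-regular* if, for each $i>0$, the locus
$$\{P\in\operatorname{Pic}^0(X):H^i(\mathcal F\otimes P)\ne0\}$$
has codimension greater than $i$. It is *IT(0)* if all these loci are empty.

Let $\ell\in NS(X)_{\mathbb Q}$, and let $n_X$ denote multiplication by $n$. The formal twist $\mathcal F\langle\ell\rangle$ is called IT(0), or $M$-regular, if $n_X^*\mathcal F\otimes M$ is so. Here $n$ is sufficiently divisible and $M$ is a line bundle of class $n^2\ell$. The choices do not matter. For rational $t>0$, by [JP, §§5 and 8] and [C1, Lemma 3.3],
$$\beta(L)<t\iff\mathcal I_0\langle tL\rangle\text{ is IT(0)}. \tag{2}$$

We use the following elementary properties (see [I2, §2.1]).

* **(R1)** Let $0\to\mathcal F'\to\mathcal F\to\mathcal F''\to0$ be exact, with $\mathcal F'\langle\ell\rangle$ IT(0). Then $\mathcal F\langle\ell\rangle$ is IT(0) if and only if $\mathcal F''\langle\ell\rangle$ is.
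* **(R2)** For an isogeny $\pi$, $\mathcal F\langle\ell\rangle$ is IT(0) if and only if $\pi^*\mathcal F\langle\pi^*\ell\rangle$ is.
* **(R3)** Exterior products of IT(0) twisted sheaves are IT(0). So are $\mathcal O_X\langle\ell\rangle$ for ample $\ell$, and all twists of sheaves with finite support.
* **(R4)** Let $\iota:B\to X$ be the inclusion of an abelian subvariety followed by a translation. Then $\mathcal G\langle\ell|_B\rangle$ is IT(0) on $B$ if and only if $\iota_*\mathcal G\langle\ell\rangle$ is IT(0) on $X$.

### 2.2. Multiplier ideals

We write $\mathcal J(\cdot)$ for multiplier ideals. They commute with étale pullback. We need four standard facts.

* **(J1) Nadel vanishing.** If $F\equiv cL$ is an effective $\mathbb Q$-divisor and $t>c$ is rational, then $\mathcal J(F)\langle tL\rangle$ is IT(0). This is [La, Theorem 9.4.8] applied to $n_X^*F$.
* **(J2) Bertini.** If $G$ is a general member of a linear system and $0<\varepsilon<1$, then $\mathcal J(F+\varepsilon G)=\mathcal J(F)$ off the base locus [La, Example 9.2.29].
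* **(J3) Generic restriction.** For a general fibre $Y$ of a smooth morphism between smooth varieties, $\mathcal J(F|_Y)=\mathcal J(F)\cdot\mathcal O_Y$ [La, Theorem 9.5.35].
* **(J4) Summation** [T, JoMi]. For nonzero ideals $\mathfrak b_i$ on a smooth variety and $c>0$,
$$\mathcal J\big((\mathfrak b_0+\dots+\mathfrak b_m)^c\big)=\sum_{\lambda_i\ge0,\ \sum\lambda_i=c}\mathcal J(\mathfrak b_0^{\lambda_0}\cdots\mathfrak b_m^{\lambda_m}).$$

### 2.3. Valuations

A *valuation* will mean a nontrivial real valuation $v$ of $\mathbb C(X)$, trivial on $\mathbb C$, with finite log discrepancy $A(v)$. See [JoMu] or [BJ, §1]. We have $A(v)>0$, and $A(cv)=cA(v)$ for $c>0$.

Let $Z(v)\subsetneq X$ be the centre of $v$, regarded as an irreducible closed subvariety. The valuation ideals are $\mathfrak a_i(v)=\{f:v(f)\ge i\}$. We have $\mathfrak a_0(v)=\mathcal O_X$, and for $i>0$ the zero set of $\mathfrak a_i(v)$ is $Z(v)$.

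Log canonical thresholds satisfy $\operatorname{lct}(\mathfrak b)=\inf_vA(v)/v(\mathfrak b)$, and the same holds on open subsets of $X$. This implies the following.

* **(V1)** If $\sum\lambda_i\,v(\mathfrak b_i)\ge A(v)$, then $\mathcal J(\prod\mathfrak b_i^{\lambda_i})\subseteq\mathcal I_{Z(v)}$. In particular, if $F$ is an effective $\mathbb Q$-divisor with $v(F)\ge A(v)$, then $\mathcal J(F)\subseteq\mathcal I_{Z(v)}$.

Indeed, otherwise the pair is klt near the generic point of $Z(v)$. It stays klt there when the exponents are slightly increased, which forces $A(v)>\sum\lambda_iv(\mathfrak b_i)$.

Jonsson and Mustață proved that the log canonical threshold of a graded sequence of ideals is computed by a valuation [JoMu, Theorem A]. We use this in the following form.

* **(V2)** Let $(\mathfrak c_m)_{m\geq1}$ be nonzero ideals with $\mathfrak c_m\mathfrak c_n\subseteq\mathfrak c_{m+n}$. Suppose that $m\operatorname{lct}(\mathfrak c_m)\le C<\infty$ for all $m$. Then there is a valuation $u$ with $A(u)=1$ and $u(\mathfrak c_m)\ge m/C$ for all $m$.

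### 2.4. The stability threshold

Put $N_m=h^0(L^m)$, so that $N_m=m^g(L^g)/g!$ for $m\ge1$. An *$m$-basis divisor* is a $\mathbb Q$-divisor
$$D=\frac1{mN_m}\sum_{i=1}^{N_m}\operatorname{div}(s_i)\equiv L,$$
where $(s_i)$ is a basis of $H^0(L^m)$. Set
$$\delta_m=\inf_D\operatorname{lct}(D),\qquad S_m(v)=\max_Dv(D),$$
with $D$ ranging over the $m$-basis divisors.

A basis is *compatible* with a filtration if every step of the filtration is spanned by basis vectors. Any two filtrations of a finite-dimensional vector space admit a common compatible basis [AZ, Lemma 3.1]. A valuation $v$ filters $H^0(L^m)$ by the subspaces $\{s:v(s)\ge\lambda\}$. Every basis compatible with this filtration attains the maximum $S_m(v)$.

**Theorem 2.1** (Blum–Jonsson [BJ, Theorems A, C and E]). *The limits $S(v)=\lim_m S_m(v)$ and $\delta(L)=\lim_m\delta_m$ exist and are finite, and*
$$0<\delta(L)=\inf_v\frac{A(v)}{S(v)}.$$
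*The infimum is attained by a valuation.*

This theorem holds for any ample line bundle on a complex projective variety with klt singularities. No Fano hypothesis is needed. From now on we write $\delta=\delta(L)$.

The next bound is a case of [BJ, Theorem D].

**Lemma 2.2.** $\delta\le(g+1)/d(X)$.

*Proof.* Let $v=\operatorname{ord}_0$, so that $A(v)=g$, and put $d=d(X)$. Then
$$mN_mS_m(v)=\sum_{j\ge1}h^0(L^m\otimes\mathcal I_0^j)\ge\sum_{j\ge1}\max\Big\{0,\ N_m-\binom{g+j-1}{g}\Big\}.$$
Divide by $mN_m$ and let $m\to\infty$. This gives
$$S(v)\ge\int_0^d\big(1-(s/d)^g\big)\,ds=\frac{g}{g+1}\,d.$$
Hence $\delta\le A(v)/S(v)\le(g+1)/d$. ∎

## 3. A minimizing valuation centred on an abelian subvariety

Call a valuation $v$ a *minimizer* if $A(v)=1$ and $S(v)=1/\delta$. By Theorem 2.1, minimizers exist, and $S(u)\le1/\delta$ for every valuation $u$ with $A(u)=1$.

**Lemma 3.1.** *If $v$ is a minimizer and $x\in X$, then the translate of $v$ by $x$ is a minimizer with centre $x+Z(v)$.*

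*Proof.* Translation preserves log discrepancies and replaces $L$ by $L\otimes P$ for some $P\in\operatorname{Pic}^0(X)$. Displaying the line bundle in the notation, it suffices to show that $S(L\otimes P;v)=S(L;v)$.

The ample line bundle $L\otimes P^{m+1}$ has a nonzero section. Multiplication by this section embeds $H^0(L^m)$ into $H^0((L\otimes P)^{m+1})$ and does not decrease $v$. Take a basis of $H^0(L^m)$ compatible with $v$, and extend its image to a basis. We obtain
$$(m+1)N_{m+1}\,S_{m+1}(L\otimes P;v)\ge mN_m\,S_m(L;v).$$
In the limit, $S(L\otimes P;v)\ge S(L;v)$. The reverse inequality follows by symmetry. ∎

**Lemma 3.2.** *Let $v,w$ be valuations with $A(v)=A(w)=1$ and $Z(v)\cap Z(w)\neq\emptyset$. Then there is a valuation $u$ such that*
$$A(u)=1,\qquad Z(u)\subseteq Z(v)\cap Z(w),\qquad S(u)\ge\tfrac12\big(S(v)+S(w)\big).$$

*Proof.* For $0\le i\le m$ define
$$\mathfrak b_{m,i}=\mathfrak a_i(v)\cap\mathfrak a_{m-i}(w),\qquad\mathfrak c_m=\sum_{i=0}^m\mathfrak b_{m,i}.$$
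These ideals are nonzero, and $\mathfrak c_m\mathfrak c_n\subseteq\mathfrak c_{m+n}$. The ideal $\mathfrak c_m$ contains $\mathfrak a_m(v)+\mathfrak a_m(w)$, so its zero set lies in $Z(v)\cap Z(w)$.

*Step 1: construction of $u$.* Let $m\ge 1$, and let $\lambda_0,\dots,\lambda_m\ge0$ have sum $2/m$. Since $v(\mathfrak b_{m,i})+w(\mathfrak b_{m,i})\ge m$, we have
$$\sum_i\lambda_i\,v(\mathfrak b_{m,i})+\sum_i\lambda_i\,w(\mathfrak b_{m,i})\ge2.$$
One of the two sums is therefore at least $1$. By (V1), the ideal $\mathcal J(\prod_i\mathfrak b_{m,i}^{\lambda_i})$ is contained in $\mathcal I_{Z(v)}$ or in $\mathcal I_{Z(w)}$. Now (J4) gives
$$\mathcal J(\mathfrak c_m^{2/m})\subseteq\mathcal I_{Z(v)}+\mathcal I_{Z(w)}.$$
The right side is a proper ideal because the centres meet. Hence $m\operatorname{lct}(\mathfrak c_m)\le2$.

By (V2), there is a valuation $u$ with $A(u)=1$ and $u(\mathfrak c_m)\ge m/2$ for all $m$. Since $u(\mathfrak c_1)>0$, we have $Z(u)\subseteq Z(v)\cap Z(w)$.

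*Step 2: comparison on divisors.* Let $G$ be an effective divisor. Let $f$ be an equation for $G$ on an affine neighbourhood of the generic point of $Z(u)$. This neighbourhood also contains the generic points of $Z(v)$ and $Z(w)$. For every $n\geq1$,
$$f^n\in\mathfrak c_{\lfloor nv(f)\rfloor+\lfloor nw(f)\rfloor},\qquad\text{so}\qquad n\,u(f)\ge\tfrac12\big(\lfloor nv(f)\rfloor+\lfloor nw(f)\rfloor\big).$$
Letting $n\to\infty$ gives $u(G)\ge\frac12(v(G)+w(G))$. The same inequality follows for effective $\mathbb Q$-divisors.

*Step 3: the bound on $S(u)$.* Let $D_m$ be an $m$-basis divisor whose basis is compatible with both $v$ and $w$. Then
$$S_m(u)\ge u(D_m)\ge\tfrac12\big(v(D_m)+w(D_m)\big)=\tfrac12\big(S_m(v)+S_m(w)\big).$$
Let $m\to\infty$. ∎

**Proposition 3.3.** *There is a minimizer whose centre is an abelian subvariety $B\subsetneq X$, possibly zero.*

*Proof.* Choose a minimizer $v$ whose centre $B$ has the smallest possible dimension. By Lemma 3.1 we may assume that $0\in B$.

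Let $z\in B$. By Lemma 3.1 there is a minimizer $w$ with centre $B-z$. Both $B$ and $B-z$ contain $0$. Lemma 3.2 therefore gives a valuation $u$ with
$$A(u)=1,\qquad S(u)\ge1/\delta,\qquad Z(u)\subseteq B\cap(B-z).$$
Thus $u$ is a minimizer, and so $\dim Z(u)\ge\dim B$. Since $B$ and $B-z$ are irreducible of the same dimension, we get $B=Z(u)=B-z$.

This holds for all $z\in B$, so $B$ is closed under subtraction. It is therefore an irreducible closed subgroup of $X$. It is proper because $v$ is nontrivial. ∎

## 4. Proof of Theorem C

Fix a minimizer $v$ whose centre is an abelian subvariety $B\subsetneq X$. We treat two cases together.

* **Case 1:** $W=B$ and $\theta=g/(g+1)$.
* **Case 2:** $W=(x+B)\cup(y+B)$ and $\theta=1$. The two cosets may coincide.

In both cases $W$ has its reduced structure. We must show that $\mathcal I_W\langle tL\rangle$ is IT(0) for all rational $t>\theta\delta$.

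**Proposition 4.1.** *For every $t>\theta\delta$ there is an effective $\mathbb Q$-divisor $F\equiv cL$, with $c<t$, such that the zero set of $\mathcal J(F)$ is exactly $W$.*

*Proof.* In Case 1 let $\mathcal V=\{v\}$. In Case 2 let $\mathcal V$ consist of the translates of $v$ by $x$ and by $y$. The members of $\mathcal V$ are minimizers, and the union of their centres is $W$.

*Step 1: basis divisors.* We construct $m$-basis divisors $D_m$ and $\mathbb Q$-divisors $\Delta_m$ such that
$$0\le\Delta_m\le D_m,\qquad\Delta_m\equiv\theta_mL\ \text{ with }\ \theta_m\to\theta,\qquad w(\Delta_m)=S_m(w)\ \text{ for all }w\in\mathcal V. \tag{3}$$

In Case 2, take a basis compatible with both members of $\mathcal V$, and put $\Delta_m=D_m$.

In Case 1 there is only one valuation, so we can use the second filtration to lower the class. Since $|2L|$ is basepoint free, there is a section $\sigma\in H^0(L^2)$ whose divisor $H$ does not contain $B$. Thus $v(H)=0$. Choose a basis of $H^0(L^m)$ compatible both with $v$ and with the filtration
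$$H^0(L^m)\supseteq\sigma H^0(L^{m-2})\supseteq\sigma^2H^0(L^{m-4})\supseteq\cdots.$$
Let $D_m$ be the associated basis divisor. For $1\le j\le m/2$, exactly $N_{m-2j}$ basis vectors are divisible by $\sigma^j$. Hence $D_m\ge h_mH$, where
$$h_m=\frac1{mN_m}\sum_{1\le j\le m/2}N_{m-2j}\ \longrightarrow\ \int_0^{1/2}(1-2s)^g\,ds=\frac1{2(g+1)}.$$
Put $\Delta_m=D_m-h_mH$. Then $\theta_m=1-2h_m$ tends to $g/(g+1)$, and $v(\Delta_m)=v(D_m)=S_m(v)$. This proves (3).

*Step 2: perturbation.* Choose $r\geq1$ such that $\mathcal I_W\otimes L^r$ is globally generated. Choose a rational $\varepsilon\in(0,1)$ with $\theta\delta+\varepsilon r<t$. We have $w(\mathcal I_W)>0$ for each $w\in\mathcal V$, so there is a rational $\lambda\in(0,\delta)$ with
$$\lambda/\delta+\varepsilon\,w(\mathcal I_W)>1\qquad\text{for all }w\in\mathcal V.$$
Recall that $\delta_m\to\delta$, $\theta_m\to\theta$ and $S_m(w)\to1/\delta$. We can therefore fix $m$ so large that
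$$\lambda<\delta_m,\qquad c:=\lambda\theta_m+\varepsilon r<t,\qquad\lambda S_m(w)+\varepsilon\,w(\mathcal I_W)>1\ \text{ for all }w\in\mathcal V.$$
Let $G$ be the divisor of a general section of $\mathcal I_W\otimes L^r$, and set
$$F=\lambda\Delta_m+\varepsilon G\equiv cL.$$

Since $\Delta_m\le D_m$ and $\lambda<\delta_m\le\operatorname{lct}(D_m)$, we have $\mathcal J(\lambda\Delta_m)=\mathcal O_X$. By (J2), $\mathcal J(F)$ is trivial outside $W$.

On the other hand, each $w\in\mathcal V$ satisfies
$$w(F)\ge\lambda S_m(w)+\varepsilon\,w(\mathcal I_W)>1=A(w).$$
By (V1), $\mathcal J(F)$ vanishes along each $Z(w)$, hence along $W$. ∎

The ideal $\mathcal J(F)$ need not be radical. The next lemma passes to its radical and so completes the proof of Theorem C.

**Lemma 4.2.** *Let $W$ be a finite union of cosets of an abelian subvariety $B\subsetneq X$. Let $F\equiv cL$ be an effective $\mathbb Q$-divisor such that $\mathcal J(F)$ has zero set $W$. Then $\mathcal I_W\langle tL\rangle$ is IT(0) for every rational $t>c$.*

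*Proof.* By Poincaré's reducibility theorem [BL, §5.3], there is an abelian subvariety $B'$ such that the addition map $\mu:B\times B'\to X$ is an isogeny and
$$\mu^*L\equiv L|_B\boxtimes L|_{B'}.$$
The set $\Gamma=W\cap B'$ is finite, and $\mu^{-1}(W)=B\times\Gamma$. Since $\mu$ is étale,
$$\mu^*\mathcal I_W=\mathcal O_B\boxtimes\mathcal I_{\Gamma/B'},$$
and $\mathcal J(\mu^*F)$ has zero set $B\times\Gamma$.

Let $F'$ be the restriction of $\mu^*F$ to $\{z\}\times B'$ for a general $z\in B$. Then $F'\equiv cL|_{B'}$, and by (J3) the zero set of $\mathcal J(F')$ is $\Gamma$. So $\mathcal J(F')\subseteq\mathcal I_{\Gamma/B'}$, and the quotient has finite support.

By (J1), $\mathcal J(F')\langle tL|_{B'}\rangle$ is IT(0). By (R1) and (R3), so is $\mathcal I_{\Gamma/B'}\langle tL|_{B'}\rangle$. By (R3) again,
$$\mu^*\mathcal I_W\langle t\mu^*L\rangle=\mathcal O_B\langle tL|_B\rangle\boxtimes\mathcal I_{\Gamma/B'}\langle tL|_{B'}\rangle$$
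is IT(0). Now apply (R2). ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** We use induction on $g$. If $\beta(L)\le g/d(X)$, then $X$ itself is the required subvariety. So assume that $\beta(L)>g/d(X)$.

Let $B\subsetneq X$ be as in Theorem C. By Lemma 2.2, $\frac g{g+1}\delta\le g/d(X)$. Hence $\mathcal I_B\langle tL\rangle$ is IT(0) for all rational $t>g/d(X)$. By (2) and our assumption, $B\neq0$. In particular this case cannot occur for $g=1$, which starts the induction.

Apply (R1), (R4) and (2) to the exact sequence
$$0\to\mathcal I_B\to\mathcal I_0\to\mathcal I_{0/B}\to0.$$
For every rational $t>g/d(X)$ we obtain
$$\beta(L)<t\iff\beta(L|_B)<t.$$
Since $\beta(L)>g/d(X)$, this forces $\beta(L)=\beta(L|_B)$. The induction hypothesis for $(B,L|_B)$ now gives the required abelian subvariety. ∎

**Proof of Theorem B.** We again use induction on $g$. Lemma 2.2 and the hypothesis give $\delta<1$. Let $B$ be as in Theorem C, and put $W=(x+B)\cup(y+B)$. Then $\mathcal I_W\otimes L$ is IT(0).

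If $B=0$, then $W=\{x,y\}$ and we are done. This covers $g=1$.

Suppose that $B\ne0$. By (R1) and the sequence
$$0\to\mathcal I_W\to\mathcal I_{\{x,y\}}\to\mathcal I_{\{x,y\}/W}\to0,$$
it suffices to show that $\mathcal I_{\{x,y\}/W}\otimes L$ is IT(0). Note that $(B,L|_B)$ satisfies the hypothesis of the theorem.

If $x+B=y+B$, the claim follows from (R4) and the induction hypothesis, applied to the points $0$ and $y-x$ of $B$.

Otherwise the two cosets are disjoint, and $\mathcal I_{\{x,y\}/W}$ is the direct sum of two translates of $\mathcal I_{0/B}$. Theorem A gives $\beta(L|_B)<1$, so the claim follows from (2) and (R4).

Finally, the vanishing of $H^1(\mathcal I_{\{x,y\}}\otimes L)$ shows that $H^0(L)\to L|_x\oplus L|_y$ is surjective for all $x\neq y$. So $|L|$ is basepoint free and defines an injective morphism. ∎

## 6. Further consequences and sharpness

The equality in Theorem A gives a necessary and sufficient condition for freeness.

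**Corollary 6.1.** *The bundle $L$ is basepoint free if and only if $L|_B$ is basepoint free for every abelian subvariety $B$ of dimension $b>0$ with $(L^b\cdot B)\le b^b$.*

*Proof.* Restrictions of basepoint free bundles are basepoint free. Conversely, if $L$ has a base point, then $\beta(L)=1$. Theorem A gives $B$ with $1=\beta(L|_B)\le b/d(B)$. So $L|_B$ has a base point and $(L^b\cdot B)\le b^b$. ∎

For example, an ample line bundle on any simple abelian fourfold is basepoint free if $h^0(L)\ge11$. It separates points if $h^0(L)\ge27$, and it is projectively normal if $h^0(L)\ge171$.

In [PP2, §6], generation properties of semihomogeneous bundles are deduced from regularity with respect to an auxiliary polarization. Theorem A gives criteria in terms of the slope alone. The passage from $\beta$ to such statements is known (compare [I3]), and we include the short argument.

**Corollary 6.2.** *Let $E$ and $E'$ be semihomogeneous vector bundles on $X$ with the same ample slope $\ell=c_1(E)/\operatorname{rk}E$.*

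1. *If $(\ell^b\cdot B)>b^b$ for all abelian subvarieties $B$ of dimension $b>0$, then $E$ is globally generated.*
2. *If $(\ell^b\cdot B)>(2b)^b$ for all such $B$, then $H^0(E)\otimes H^0(E')\to H^0(E\otimes E')$ is surjective.*

*Proof.* By [Mu, Propositions 6.18 and 7.3], a semihomogeneous bundle is an iterated extension of simple ones of the same slope. Each simple one pulls back, under some isogeny, to a direct sum of copies of a line bundle. By (R1) and (R2), $\mathcal F\otimes E$ is therefore IT(0) whenever $\mathcal F\langle\ell\rangle$ is.

In case 1, Theorem A applied to an integral multiple of $\ell$ shows that $\mathcal I_x\langle\ell\rangle$ is IT(0) for every $x$. So $H^1(\mathcal I_x\otimes E)=0$, and $E$ is globally generated.

In case 2, Theorem A shows that $\mathcal I_0\langle\ell/2\rangle$ is IT(0). Let $\Delta\subset X\times X$ be the diagonal. Under the isogeny $(x,y)\mapsto(x+y,x-y)$, the twisted sheaf $\mathcal I_\Delta\langle\ell\boxtimes\ell\rangle$ pulls back to
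$$\mathcal O_X\langle2\ell\rangle\boxtimes2_X^*\big(\mathcal I_0\langle\ell/2\rangle\big),$$
which is IT(0). The bundle $E\boxtimes E'$ is semihomogeneous of slope $\ell\boxtimes\ell$. Hence $H^1(\mathcal I_\Delta\otimes(E\boxtimes E'))=0$, which gives the surjectivity. ∎

**Remark 6.3 (sharpness).** For simple $X$, Theorem C and Lemma 2.2 give
$$\beta(L)\le\frac g{g+1}\,\delta(L)\le\frac g{d(X)}.$$
Take $X$ simple and $L$ of type $(1,2,\dots,2)$. Then $L^2$ has type $(2,4,\dots,4)$, and no polarization of that type is projectively normal (see [I4]). Since $\beta(L^2)=\beta(L)/2$, facts (β1) and (β2) give $\beta(L)=1$. Therefore
$$\beta(L)\,d(X)=(2^{g-1}g!)^{1/g}\ge\frac{2g}{e}.$$
The middle term equals $g$ for $g=1,2$. So the constant $g$ is optimal in those dimensions, and in no dimension can it be improved by a factor greater than $e/2\approx1.36$.
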